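\documentclass{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\dist}{dist}

\title{The ultimate scaling law for all buoyancy driven flows\\ in a container with a fixed rough boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Boussinesq system in a no-slip container heated through its boundary. We assume that the boundary temperature produces a net buoyancy force around some closed curve on the wall. This holds in a side-heated cavity, and in a Rayleigh--B\'enard cell with conducting side wall that is tilted by any nonzero angle. We construct a wall roughness, independent of the Rayleigh number $\Ra$ and the Prandtl number $\Pra$, for which \emph{every} Leray--Hopf solution satisfies
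\[
 \frac{(P\,\Ra)^{\frac12}}{(\log(\Ra/P))^{\frac32+\varepsilon}}\lesssim \Nu\lesssim \Ra^{\frac12},
 \qquad P=\min\{\Pra,1\},
\]
for large $\Ra$. The roughness is given by a continuous height function that is supported near the curve and is arbitrarily small in $L^\infty\cap W^{1,p}$, for any given $p<2$. For fixed $\Pra\le1$ the lower bound is Kraichnan's ultimate law, up to the $\varepsilon$ in the power of the logarithm. No assumption is made on the flow.
\end{abstract}

\section{Introduction}

We consider the Boussinesq system for a velocity $u=(u_1,u_2,u_3)$, a temperature $T$ and a pressure $\pi$,
\begin{align}
 \frac1\Pra(u_t+u\cdot\nabla u)-\Delta u+\nabla \pi&=\Ra\,Te_3,\tag{NS}\label{NS}\\
 \nabla\cdot u&=0,\tag{DF}\label{DF}\\
 T_t+u\cdot\nabla T-\Delta T&=0,\tag{AD}\label{AD}
\end{align}
in a rough container. Starting from a bounded Lipschitz domain $\Omega_0\subset\R^3$ and a small height function $h\ge0$, supported on a smooth part of $\partial\Omega_0$, we set
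\begin{equation}\label{domain}
 \Omega=\Omega_0\setminus\{x+\rho\,\nu(x)\mid x\in\operatorname{supp}h,\ 0\le\rho\le h(x)\},
\end{equation}
where $\nu$ is the inward unit normal. The heating is described by an open set $U\subset\R^3$, in which the wall is conducting, and a Lipschitz function $T_b:\R^3\to[0,1]$. The boundary conditions are
\begin{equation}\label{BC}
 u=0\ \text{ on }\partial\Omega,\qquad T=T_b\ \text{ on }\partial\Omega\cap U,\qquad
 n\cdot\nabla T=0\ \text{ on }\partial\Omega\setminus U,
\end{equation}
with $n$ the outward normal. Writing $\la f\ra_t=\frac1t\int_0^t\int_\Omega f$, we measure the vertical heat transport by the Nusselt numbers
\begin{equation}\label{Nudef}
 \underline\Nu=\liminf_{t\to\infty}\la u_3T\ra_t,\qquad \overline\Nu=\limsup_{t\to\infty}\la u_3T\ra_t .
\end{equation}
In a flat layer this differs from the usual definition only by a normalization and by the conductive contribution $1$.

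The central question about $\Nu$ is whether it follows the classical law $\Ra^{\frac13}$ as $\Ra\to\infty$, or the ultimate law $(\Pra\,\Ra)^{\frac12}$ of Spiegel \cite{Spi71}, to which Kraichnan \cite{Kra62} attached the factor $(\log\Ra)^{-\frac32}$ at small Prandtl number. Almost all rigorous results are upper bounds. Between flat no-slip plates $\Nu\lesssim\Ra^{\frac12}$ \cite{How63,DC96}, and the exponent drops to $\frac13$, up to a logarithm, at large $\Pra$ \cite{CNO16}. Between stress-free plates in two dimensions, the exponent $\frac5{12}$ of \cite{WD11} was recently lowered to $\frac25$ \cite{DJLW26}. Navier-slip plates are treated in \cite{DNN22,BN24}.

Rough walls have long been proposed as a route to the ultimate regime. Exponents close to $\frac12$ were measured in a cell in which all walls, including the side wall, were rough \cite{RCCH01}, and were found numerically over sinusoidal plates \cite{TSW17}. However, the simulations in \cite{ZSVL17} return to the exponent $\frac13$ at larger $\Ra$, and using several roughness scales widens the range of the exponent $\frac12$ \cite{ZSSVL19}. Goluskin and Doering \cite{GD16} proved $\Nu\lesssim\Ra^{\frac12}$ for no-slip walls with $h\in W^{1,2}$. Bleitner and Nobili \cite{BN23} obtained this exponent for rough Navier-slip walls in two dimensions, and smaller exponents for smoother walls at large $\Pra$. They point out that confirming the exponent $\frac12$ requires a lower bound or a flow that saturates the upper bound.

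Little is known in that direction. The flows in \cite{TD17,Kum22} reach the corresponding transport rate, up to logarithms in the first case, but they are not solutions of \eqref{NS}. F\"oldes and Park \cite{FP26} proved a lower bound of order $\Ra^{\frac7{192}}$ at infinite Prandtl number, after adding noise to the temperature equation.

In this paper we prove the ultimate law, up to logarithms, for all solutions in one fixed rough container. Some asymmetry of the heating is needed for such a statement, since the level Rayleigh--B\'enard cell with flat plates has a motionless solution for every $\Ra$. We assume the following.

\medskip
\noindent\textbf{Assumption (A).} \emph{There is a smooth simple closed curve $\CC\subset\partial\Omega_0$, near which $\partial\Omega_0$ is smooth, such that $\CC$ has a horizontal tangent outside a compact subset of $U$ and}
\[
 \Theta:=\oint_\CC T_b\,dx_3\neq0 .
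\]

This holds as soon as a smooth horizontal contour of the wall passes through two conducting points with different temperatures. The following configurations satisfy it (see Section \ref{app-examples}):
\begin{itemize}
\item a cavity with one hot and one cold side wall, insulated elsewhere, with rounded vertical edges;
\item a cylindrical Rayleigh--B\'enard cell whose side wall is held at the linear conduction profile, tilted by any angle in $(0,\pi)$, however small;
\item a smooth Rayleigh--B\'enard cell with insulated side wall in which, because of tilt or topography, a smooth horizontal contour meets both plates.
\end{itemize}

Our main result is the following. Weak solutions are defined in Section \ref{sec-weak}, and they exist globally for all initial data of finite energy with $0\le T_0\le1$.

\begin{theorem}\label{main}
Assume \textup{(A)}, and let $\varepsilon>0$ and $1\le p<2$. There are a continuous function $h\ge0$ and constants $c,C,\Ra_0>0$ with the following properties. The function $h$ is smooth away from $\CC$, is supported within distance $\varepsilon$ of $\CC$, and satisfies $\|h\|_\infty+\|h\|_{W^{1,p}}\le\varepsilon$. For all $\Pra>0$ and $\Ra\ge\Ra_0$, every weak solution of \eqref{NS}, \eqref{DF}, \eqref{AD}, \eqref{BC} in the domain \eqref{domain} satisfies
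\begin{equation}\label{mainbound}
 c\,\frac{(P\,\Ra)^{\frac12}}{(\log(\Ra/P))^{\frac32+\varepsilon}}
 \le\frac1\Ra\liminf_{t\to\infty}\la|\nabla u|^2\ra_t
 \le\underline\Nu\le\overline\Nu\le C\,\Ra^{\frac12},
\end{equation}
where $P=\min\{\Pra,1\}$.
\end{theorem}

The domain is chosen once, before $\Ra$, $\Pra$ and the solution. Hence, for each fixed $\Pra$, all solutions have $\Nu=\Ra^{\frac12+o(1)}$, whether they are steady or turbulent, stable or unstable. To our knowledge this is the first unconditional proof of the ultimate exponent for convection driven through the boundary.

The bound \eqref{mainbound} also gives the zeroth law of turbulence up to a logarithm. In free-fall units the viscous dissipation equals $\Pra^{-\frac12}\Ra^{-\frac32}\la|\nabla u|^2\ra_t$. For fixed $\Pra$ its long-time average therefore lies between constant multiples of $(\log\Ra)^{-\frac32-\varepsilon}$ and $1$.

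When the conducting walls have only two temperatures, one usually defines the Nusselt number as the heat flux through the hot wall, as in \cite{GD16,BN23}. The long-time average of this flux is that of $\int_\Omega|\nabla T|^2$, and it obeys the same law.

\begin{theorem}\label{wall}
In the setting of Theorem \ref{main}, suppose that $T_b$ takes only the values $0$ and $1$ on $U\cap\overline{\Omega_0}$. Then, with possibly different constants $c$ and $C$,
\[
 c\,\frac{(P\,\Ra)^{\frac12}}{(\log(\Ra/P))^{\frac32+\varepsilon}}-1
 \le\liminf_{t\to\infty}\la|\nabla T|^2\ra_t\le\limsup_{t\to\infty}\la|\nabla T|^2\ra_t\le C\,\Ra^{\frac12}.
\]
\end{theorem}

The roughness consists of very thin hairs, arranged in bands parallel to $\CC$ that become denser as they approach $\CC$. Heuristically, a band acts as a porous medium with a drag and a heat exchange rate of the same size $\gamma$. Buoyancy drives the fluid through the band at speed $\Ra/\gamma$, while the band can exchange a heat flux of order $\gamma$. These balance at $\gamma\approx\Ra^{\frac12}$, and for every $\Ra$ one of the bands is close to this value.

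The proof tests \eqref{NS} with a field that circulates inside this band. The main obstacle to a lower bound at finite $\Pra$ is that an unknown Reynolds stress could balance the buoyancy. Inside the band this stress is controlled by the dissipation, with the small factor $1/\gamma$, so nothing needs to be known about the flow elsewhere. The logarithm appears because infinitely many bands must fit into a finite width.

Several ingredients are borrowed. The idea of bypassing the thermal boundary layer underlies the radiatively heated experiments of \cite{LAG18} and the simulations with permeable walls of \cite{KMSK21}. Testing the momentum equation with a fixed solenoidal field is a standard device in the theory of body-forced turbulence \cite{DF02}. The logarithmic cut-offs come from homogenization in perforated domains \cite{CM82,All91}. Given a suitable cut-off function, our upper bound follows \cite{Sei15,GD16}. The boundary layer used there does not apply to our walls, and we replace it in Proposition \ref{cutoff}.

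We stress what is not proved. The theorems say nothing about flat walls, or about heating that violates (A). Our height function is not in $W^{1,2}$, so it lies just outside the class of \cite{GD16}, and we do not treat slip conditions. The mechanism is not the turbulent boundary layer of \cite{Kra62}, and we do not claim that the power $\frac32$ of the logarithm is optimal.

\section{Preliminaries}

Throughout, $a\lesssim b$ means $a\le Cb$ with a constant that depends only on $\Omega_0$, $U$, $T_b$, $\CC$, $\varepsilon$ and $p$, and $a\simeq b$ means $a\lesssim b\lesssim a$. Functions in $H^1_0(\Omega)$ are extended by zero to $\R^3$.

\subsection{Weak solutions}\label{sec-weak}

Let $V$ and $H$ be the closures of the divergence-free fields in $C_c^\infty(\Omega)$ in $H^1$ and in $L^2$, respectively. Let
\[
 H^1_U=\{\eta\in H^1(\Omega)\mid \zeta\eta\in H^1_0(\Omega)\text{ for all }\zeta\in C_c^\infty(U)\}.
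\]
This is a closed subspace of $H^1(\Omega)$ that contains $H^1_0(\Omega)$.

\begin{definition}
A weak (Leray--Hopf) solution is a pair $(u,T)$ with
\[
 u\in C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V),\qquad 0\le T\le1,\qquad T-T_b\in L^2_{\rm loc}([0,\infty);H^1_U),
\]
such that, for all divergence-free $\varphi\in C_c^\infty(\Omega)$ and all $\eta\in H^1_U$,
\begin{align}
 \frac1\Pra\Big(\frac d{dt}\int_\Omega u\cdot\varphi-\int_\Omega u\otimes u:\nabla\varphi\Big)+\int_\Omega\nabla u:\nabla\varphi&=\Ra\int_\Omega T\varphi_3,\label{weaku}\\
 \frac d{dt}\int_\Omega T\eta&=\int_\Omega(uT-\nabla T)\cdot\nabla\eta,\label{weakT}
\end{align}
and such that, for all $t>0$,
\begin{equation}\label{energy}
 \frac{\|u(t)\|_2^2-\|u(0)\|_2^2}{2\,\Pra\,t}+\la|\nabla u|^2\ra_t\le\Ra\,\la u_3T\ra_t .
\end{equation}
\end{definition}

We will use three standard facts. First, $\int_\Omega u\cdot\nabla F=0$ for $u\in V$ and $F\in H^1(\Omega)$. Second, $uT-\nabla T$ is square integrable in space and time, so $T_t\in L^2_{\rm loc}((H^1_U)')$. After mollifying in time, we may therefore use the chain rule and test \eqref{weakT} with Lipschitz functions of $x$ and $T$ that belong to $H^1_U$. Third, \eqref{energy}, $|T|\le 1$ and the Poincar\'e inequality give
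\begin{equation}\label{growth}
 \|u(t)\|_2=O(t^{\frac12})\quad\text{as }t\to\infty .
\end{equation}

\subsection{The rough boundary}\label{sec-rough}

We orient $\CC$ so that $\Theta>0$. Near $\CC$ we use smooth coordinates
\[
 x=X(\xi)=Y(s,y)+\rho\,\nu(Y(s,y)),\qquad \xi=(s,y,\rho)\in(\R/\mathbb Z)\times(-a,a)^2,
\]
where $Y$ parametrizes a neighbourhood of $\CC=Y(\cdot,0)$ in $\partial\Omega_0$. In these coordinates $\Omega_0=\{\rho>0\}$. Lengths, volumes and Sobolev norms in $x$ and in $\xi$ are comparable, and we pass between them without comment.

Fix $\mu=\varepsilon/4$ and an integer $M\ge4$ with $M(2-p)>1$. For $j\ge j_0$ set
\begin{equation}\label{param}
\begin{gathered}
 y_j=j^{-\mu},\qquad d_j=y_j-y_{j+1}\simeq j^{-1-\mu},\\
 \lambda_j=2^{-j},\qquad R_j=\lambda_j^{M},\qquad r_j=\lambda_j^{2M},\qquad \gamma_j=\frac{4^j}{j}.
\end{gathered}
\end{equation}
We take $j_0$ so large that $y_{j_0}\ll a$, that $\lambda_j\ll d_j$, and that $\gamma_j$, $\gamma_jd_j$ and $\gamma_jd_j^{1/2}y_j$ grow by a factor between $2$ and $8$ from each $j\ge j_0$ to the next. The $j$-th band is
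\[
 W_j=\{y_{j+1}\le y\le y_j,\ 0\le\rho\le y\}.
\]
The bands form a wedge whose edge is $\CC$.

Let $\mathcal P_j$ be the set of points $q=(q_s,q_y)$ of the lattice $\lambda_j\mathbb Z^2$, taken modulo $1$ in $s$, with $y_{j+1}+\lambda_j\le q_y\le y_j-\lambda_j$. Then $\#\mathcal P_j\simeq4^jd_j$. At $q$ we place a hair of radius $r_j$ and height $\ell_q=q_y-\lambda_j\ge y_{j+1}$. More precisely, let $\beta$ be smooth and nonincreasing, with $\beta=1$ on $[0,\frac12]$ and $\beta=0$ on $[1,\infty)$, and define
\begin{equation}\label{hdef}
 h=\sum_{j\ge j_0}\sum_{q\in\mathcal P_j}h_q,\qquad h_q(s,y)=\ell_q\,\beta\big(|(s,y)-q|/r_j\big).
\end{equation}
The hair and its axis are
\[
 H_q=\{|(s,y)-q|\le r_j,\ 0\le\rho\le h_q\}\subset W_j,\qquad I_q=\{q\}\times[0,\ell_q].
\]
The heights tend to zero at $\CC$, so $h$ is continuous, and it is smooth away from $\CC$. Moreover
\[
 \|h\|_\infty\le y_{j_0},\qquad \|\nabla h\|_p^p\lesssim\sum_{j\ge j_0}4^jr_j^{2-p},
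\]
with a constant independent of $j_0$. The series converges because $M(2-p)>1$. Thus $h$ has the properties listed in Theorem \ref{main} once $j_0$ is large, and we fix such a $j_0$.

Finally, let $\kappa$ be smooth and nondecreasing, with $\kappa=0$ on $(-\infty,\frac12]$ and $\kappa=1$ on $[1,\infty)$. For $q\in\mathcal P_j$ we define
\begin{equation}\label{wq}
 w_q=\kappa\left(\frac{\log(\dist(\xi,I_q)/r_j)}{\log(R_j/r_j)}\right),\qquad Z_q=\{\dist(\xi,I_q)\le R_j\}.
\end{equation}
The function $w_q$ vanishes in a neighbourhood of $H_q$ and equals $1$ outside the tube $Z_q$. The tubes are disjoint. Since $\log(R_j/r_j)\simeq j$,
\begin{equation}\label{gradwq}
 |\nabla w_q|\lesssim\frac{1}{j\dist(\xi,I_q)}\,\mathbf 1_{\{r_j\le\dist(\xi,I_q)\le R_j\}} .
\end{equation}

\section{A-priori bounds}

We first show that the hairs improve the Poincar\'e inequality in $W_j$ by the factor $\gamma_j$. We then construct a replacement for the usual boundary layer profile, and use it to estimate the temperature.

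\subsection{Poincar\'e inequalities}

We use the following elementary fact several times. Suppose that every point of a set $N$ lies within distance $C\ell$ of a ball of radius $\ell/C$ contained in a set $G$. Then
\begin{equation}\label{thick}
 \int_Nf^2\lesssim\int_Gf^2+\ell^2\int_{N^*}|\nabla f|^2,
\end{equation}
where $N^*$ is the $C'\ell$-neighbourhood of $N$. To see this, cover $N$ by balls of radius $\ell$ with bounded overlap and apply the Poincar\'e inequality on a fixed dilate of each ball.

\begin{lemma}\label{poincare}
Every $f\in H^1_0(\Omega)$ satisfies
\begin{equation}\label{P1}
 \sum_{j\ge j_0}\gamma_j\int_{W_j}f^2\lesssim\|\nabla f\|_2^2 .
\end{equation}
Moreover, for $q\in\mathcal P_j$ and with $Z_q^*=\{\dist(\xi,I_q)\le CR_j\}$,
\begin{equation}\label{P2}
 \int_{Z_q}f^2\lesssim jR_j^2\int_{Z_q^*}|\nabla f|^2,\qquad
 \int_{Z_q\cap\{0<\rho<\ell_q\}}\frac{f^2}{\dist(\xi,I_q)}\lesssim jR_j\int_{Z_q}|\nabla f|^2 .
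\end{equation}
\end{lemma}

\begin{proof}
Fix $q\in\mathcal P_j$ and $\rho\le\ell_q$, and use polar coordinates $(r,\vartheta)$ around $q$ in the $(s,y)$-plane. The function $f$ vanishes for $r\le r_j/2$. By the Cauchy--Schwarz inequality, for $r_j/2\le r\le\lambda_j/2$,
\begin{equation}\label{circle}
 \int_0^{2\pi}f(r,\vartheta,\rho)^2\,d\vartheta\le\log\frac{2r}{r_j}\int_{|(s,y)-q|\le r}|\nabla f|^2\,ds\,dy
 \lesssim j\int_{|(s,y)-q|\le r}|\nabla f|^2\,ds\,dy .
\end{equation}
Integrating in $dr\,d\rho$ gives the second estimate in \eqref{P2}.

Now let $\ell\in\{R_j,\lambda_j/2\}$ and $G_q=\{r\le\ell,\ -2\ell\le\rho\le\ell_q\}$. Integrating \eqref{circle} in $r\,dr\,d\rho$ gives
\[
 \int_{G_q}f^2\lesssim j\ell^2\int_{G_q}|\nabla f|^2 .
\]
For $\ell=R_j$ we apply \eqref{thick} with $N=Z_q$ and $G=G_q$, and obtain the first estimate in \eqref{P2}. For $\ell=\lambda_j/2$ we apply it with $N=W_j$ and $G=\bigcup_{q\in\mathcal P_j}G_q$. This is allowed because every point of $W_j$ is within $C\lambda_j$ of an axis $I_q$. We obtain $\int_{W_j}f^2\lesssim\gamma_j^{-1}\int_{W_j^*}|\nabla f|^2$, where $W_j^*$ is a $C\lambda_j$-neighbourhood of $W_j$. These neighbourhoods have bounded overlap, so \eqref{P1} follows.
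\end{proof}

\subsection{A cut-off function}

Near a smooth wall, the function $\min\{1,\dist(x,\partial\Omega)/\delta\}$ has Dirichlet energy of order $1/\delta$. For our wall its energy is much larger, because the $\delta$-neighbourhood of the hairs fills all bands with $\lambda_j\ll\delta$ and a large part of the neighbouring ones. The next proposition recovers the usual estimates without any loss.

\begin{proposition}\label{cutoff}
There is $\delta_0>0$ such that for every $0<\delta\le\delta_0$ there is a Lipschitz function $w:\overline\Omega\to[0,1]$ that vanishes on $\partial\Omega$ and satisfies
\begin{equation}\label{cutoffbounds}
 \|\nabla w\|_2^2\lesssim\frac1\delta,\qquad
 \int_\Omega|f|\,\big(|\nabla w|+1-w\big)\lesssim\delta^{\frac12}\|\nabla f\|_2\quad\text{for all }f\in H^1_0(\Omega).
\end{equation}
\end{proposition}

\begin{proof}
Let $J$ be the first index with $\gamma_Jd_J\ge\delta^{-1}$, and let $K$ be the first index with $\gamma_K\ge\delta^{-2}$. For small $\delta_0$ we have $j_0<J<K$, and
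\begin{equation}\label{JK}
 \gamma_Jd_J\simeq\delta^{-1},\qquad\gamma_K\simeq\delta^{-2}.
\end{equation}
We build $w$ as a product of three factors. The bands $j\ge K$ are treated as solid. The bands $J\le j<K$ are cut off below a thin surface layer. The hairs that remain exposed are cut off one at a time.

\medskip
\textbf{Step 1: the wall and the densest bands.} Let
\[
 F=\{0\le\rho\le y\le y_K\},\qquad S=(\R^3\setminus\Omega_0)\cup X(F),\qquad
 w_0=\min\{1,\dist(x,S)/\delta\}.
\]
The set $N_0=\{0<\dist(x,S)<\delta\}$ has volume $\lesssim\delta$, so $\|\nabla w_0\|_2^2\lesssim\delta^{-1}$. By \eqref{P1} we have $\int_Sf^2\lesssim\delta^2\|\nabla f\|_2^2$. Every point of $N_0$ is within $C\delta$ of a ball of radius $\delta/C$ in $S$, so \eqref{thick} gives the same bound on $N_0$. The Cauchy--Schwarz inequality now shows that $w_0$ satisfies the second estimate in \eqref{cutoffbounds}.

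\medskip
\textbf{Step 2: the intermediate bands.} Let $m(y)$ be continuous and piecewise linear with $m(y_j)=\delta\gamma_j$. Define
\[
 \chi=\max\Big\{\frac{(y-y_{J+1})_+}{d_J},\ \big(1-m(y)(y-\rho)\big)_+\Big\}\quad\text{on }W_j,\ J\le j<K,
\]
and $\chi=1$ elsewhere. The formula gives $\chi=1$ for $\rho=y$ and for $y=y_J$. Thus $\chi$ can jump only across $\partial S$, where $w_0=0$, and $w_0\chi$ is Lipschitz.

On $W_j$ with $J\le j<K$ we have $m\simeq\delta\gamma_j\ge1/d_j$ and $|m'|\lesssim m/d_j$. The second function in the maximum is supported where $y-\rho\le1/m$. There its gradient is $\lesssim m+|m'|/m\lesssim\delta\gamma_j$. Together with \eqref{JK} this yields
\[
 \int_{W_J}|\nabla\chi|^2\lesssim\frac1{d_J}\lesssim\delta\gamma_J,\qquad
 \int_{W_j}|\nabla\chi|^2\lesssim(\delta\gamma_j)^2\frac{d_j}{\delta\gamma_j}=\delta\gamma_jd_j\quad(J<j<K).
\]
The sum of these integrals is $\lesssim\delta\gamma_K\lesssim\delta^{-1}$. Since $\sum_j d_j\le1$, we also obtain from \eqref{P1}
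\[
 \sum_{j=J}^{K-1}\int_{W_j}|f||\nabla\chi|
 \lesssim\|\nabla f\|_2\Big(\sum_{j=J}^{K-1}\frac1{\gamma_j}\int_{W_j}|\nabla\chi|^2\Big)^{\frac12}
 \lesssim\delta^{\frac12}\|\nabla f\|_2 .
\]
In the same way $\int|f|(1-\chi)\lesssim\gamma_J^{-1/2}\|\nabla f\|_2\le\delta^{\frac12}\|\nabla f\|_2$.

\medskip
\textbf{Step 3: the individual hairs.} For $j<K$ and $q\in\mathcal P_j$ we choose a cut-off $\tilde w_q$ that vanishes on $H_q$ and equals $1$ outside a set $N_q$. These sets will be disjoint, and we claim that
\begin{equation}\label{claim}
 \sum_q\int_\Omega\chi^2|\nabla\tilde w_q|^2\lesssim\frac1\delta,\qquad
 \sum_q\int_{N_q}f^2\lesssim\delta^2\|\nabla f\|_2^2 .
\end{equation}

Suppose first that $\lambda_j^3\le\delta$. We take $\tilde w_q=w_q$ and $N_q=Z_q$. Since $jR_j^2\lesssim\lambda_j^6\le\delta^2$, the second bound in \eqref{claim} follows from \eqref{P2}. The part of $Z_q$ where $\chi>0$ has length $\lesssim L_j$ in the direction of $\rho$, where
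\[
 L_j=1\quad(j\le J),\qquad L_j=\frac1{\delta\gamma_j}\quad(J<j<K).
\]
Here we used that $1/(\delta\gamma_j)\ge\delta\ge R_j$ for $j<K$. By \eqref{gradwq} each hair contributes $\lesssim L_j/j$ to the first sum in \eqref{claim}. The total contribution is therefore at most a constant times
\[
 \sum_{j<K}4^jd_j\frac{L_j}j=\sum_{j\le J}\gamma_jd_j+\frac1\delta\sum_{J<j<K}d_j\lesssim\frac1\delta .
\]

Suppose next that $\lambda_j^3>\delta$. We set $\delta_j=\min\{\delta,r_j\}$ and take
\[
 \tilde w_q=\min\{1,\dist(\xi,H_q)/\delta_j\},\qquad N_q=\{\dist(\xi,H_q)<\delta_j\}.
\]
The hair is a solid of revolution with a monotone profile, so $N_q\setminus H_q$ has volume $\lesssim\delta_jr_j$. Each such hair thus contributes $\lesssim r_j/\delta_j\le1+r_j/\delta$, and
\[
 \sum_{\lambda_j^3>\delta}4^j\Big(1+\frac{r_j}\delta\Big)\lesssim\delta^{-\frac23}+\frac1\delta\lesssim\frac1\delta .
\]
If a point of $H_q$ has height $\rho_0$ and distance $r$ from the axis, then $f$ vanishes on the cylinder $\{|(s,y)-q|\le\max\{r,r_j/2\},\ \rho\le\rho_0\}$. Hence every point of $N_q$ is within $C\delta_j$ of a ball of radius $\delta_j/C$ on which $f=0$. Now \eqref{thick} gives the second bound, and \eqref{claim} is proved.

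\medskip
\textbf{Step 4: conclusion.} The function $w=w_0\,\chi\prod_q\tilde w_q$ is Lipschitz, as the product is finite. It vanishes on $\partial\Omega$, because the hairs with $j\ge K$ lie in $F$. We have
\[
 |\nabla w|\le|\nabla w_0|+w_0|\nabla\chi|+\chi\sum_q|\nabla\tilde w_q|,\qquad
 1-w\le(1-w_0)+(1-\chi)+\sum_q\mathbf 1_{N_q}.
\]
By \eqref{claim} and the Cauchy--Schwarz inequality, the two sums contribute $\lesssim\delta^{-1}$ to $\|\nabla w\|_2^2$, and $\lesssim\delta\,(\delta^{-\frac12}+1)\|\nabla f\|_2$ to the second integral in \eqref{cutoffbounds}. The other terms were estimated in Steps 1 and 2.
\end{proof}

\subsection{A-priori estimate for the temperature}

From now on we write
\[
 D=\la|\nabla u|^2\ra_t,\qquad N=\la|\nabla T|^2\ra_t,\qquad \Nu_t=\la u_3T\ra_t .
\]
The symbol $o(1)$ denotes a quantity that tends to zero as $t\to\infty$, for a fixed solution. The energy inequality \eqref{energy} gives
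\begin{equation}\label{DNu}
 D\le\Ra\,\Nu_t+o(1).
\end{equation}

\begin{proposition}\label{temp}
Every weak solution satisfies, for all $t\ge1$,
\begin{equation}\label{tempbound}
 N+|\Nu_t|\lesssim1+D^{\frac13}.
\end{equation}
\end{proposition}

\begin{proof}
Let $w$ be given by Proposition \ref{cutoff} and set $\tau=(1-w)T_b$. Then $T-\tau=(T-T_b)+wT_b$ belongs to $H^1_U$. Testing \eqref{weakT} with it gives
\[
 \frac12\frac d{dt}\|T-\tau\|_2^2+\|\nabla T\|_2^2=\int_\Omega\nabla T\cdot\nabla\tau-\int_\Omega T\,u\cdot\nabla\tau .
\]
We have $|T|\le1$, $|T-\tau|\le1$ and $|\nabla\tau|\lesssim|\nabla w|+1-w$. Averaging in time and using \eqref{cutoffbounds} and Young's inequality, we find
\[
 N\lesssim\delta^{-1}+\delta^{\frac12}D^{\frac12}.
\]
Next we test \eqref{weakT} with $x_3w\in H^1_0(\Omega)$, which gives
\[
 \int_\Omega u_3T=\frac d{dt}\int_\Omega Tx_3w+\int_\Omega T\,u\cdot\nabla\big(x_3(1-w)\big)+\int_\Omega\nabla T\cdot\nabla(x_3w).
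\]
Therefore
\[
 |\Nu_t|\lesssim1+\delta^{\frac12}D^{\frac12}+\delta^{-\frac12}N^{\frac12}\lesssim\delta^{-1}+\delta^{\frac12}D^{\frac12}.
\]
The choice $\delta=\min\{\delta_0,D^{-\frac13}\}$ yields the claim.
\end{proof}

\section{Bounds on the Nusselt number}

\subsection{Construction of the test field}

The lower bound rests on a solenoidal field that carries a unit flux once around the band $W_j$ and avoids the hairs. Its typical size is
\[
 A_j=\frac1{d_jy_{j+1}} .
\]

\begin{lemma}\label{testfield}
There is $j_1\ge j_0$ such that for every $j\ge j_1$ there is a divergence-free field $\varphi\in C_c^\infty(\Omega)$ with the following properties. For all $u\in V$, and all $T$ with $0\le T\le1$ and $T-T_b\in H^1_U$,
\begin{align}
 \|\nabla\varphi\|_2^2&\lesssim A_j\gamma_j,\label{T1}\\
 \int_\Omega|u|^2|\nabla\varphi|&\lesssim\frac{A_j}{\gamma_jd_j}\|\nabla u\|_2^2,\label{T2}\\
 \int_\Omega T\varphi_3&\ge\frac\Theta2-C\Big(\frac{A_j}{\gamma_j}\Big)^{\frac12}\big(1+\|\nabla T\|_2\big).\label{T3}
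\end{align}
\end{lemma}

\begin{proof}
Fix $b\in C_c^\infty((\frac14,\frac34))$ with $b\ge0$ and $\int b=1$. Define
\[
 \Psi(y,\rho)=\frac1{y_{j+1}}\,b\Big(\frac\rho{y_{j+1}}\Big)\int_0^{(y-y_{j+1})/d_j}b,\qquad v=\partial_y\Psi .
\]
Then $v$ is supported in $W_j$ and
\[
 \iint v\,dy\,d\rho=1,\qquad 0\le v\lesssim A_j,\qquad|\nabla v|\lesssim A_j/d_j .
\]
To avoid the hairs we make the stream function locally independent of $(s,y)$ near each of them:
\[
 \tilde\Psi=\Psi-\sum_{q\in\mathcal P_j}(1-w_q)\big(\Psi(y,\rho)-\Psi(q_y,\rho)\big),\qquad
 \tilde v=(\partial_y\tilde\Psi,-\partial_s\tilde\Psi,0).
\]
On the support of $\tilde v$ we have $0<\rho<y_{j+1}\le\ell_q$. There $\dist(\xi,I_q)=|(s,y)-q|=:r$, so $w_q$ is smooth and independent of $\rho$, and $|\nabla^kw_q|\lesssim1/(jr^k)$ for $k=1,2$. The field $\tilde v$ is smooth and divergence-free in $\xi$. It is supported in the interior of $W_j$, vanishes near every hair, and equals $(v,0,0)$ outside the tubes $Z_q$.

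In $Z_q$ the difference $\Psi(y,\rho)-\Psi(q_y,\rho)$ is $O(A_jr)$, its gradient is $O(A_j)$, and the gradient of its $y$-derivative is $O(A_j/d_j)$. Consequently
\begin{equation}\label{vtilde}
 |\tilde v|\lesssim A_j,\qquad
 |\nabla\tilde v|\lesssim\frac{A_j}{d_j}\mathbf 1_{W_j}+\sum_{q\in\mathcal P_j}\frac{A_j}{jr}\,\mathbf 1_{\{r_j\le r\le R_j,\ 0<\rho<y_{j+1}\}} .
\end{equation}
We define $\varphi$ by the Piola transform $\varphi\circ X=DX\,\tilde v/|\det DX|$. It is divergence-free, it belongs to $C_c^\infty(\Omega)$, and $|\nabla\varphi|\circ X\lesssim|\tilde v|+|\nabla\tilde v|$.

\smallskip
Argument for \eqref{T1}: We have $|W_j|\simeq1/A_j$ and $\#\mathcal P_j\simeq4^jd_j$. By \eqref{vtilde},
\[
 \|\nabla\varphi\|_2^2\lesssim\frac{A_j}{d_j^2}+4^jd_j\,\frac{A_j^2\,y_{j+1}}{j}\lesssim A_j\gamma_j .
\]

Argument for \eqref{T2}: We apply \eqref{P1} to the first term in \eqref{vtilde}, and the second estimate in \eqref{P2} to the sum. This gives
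\[
 \int_\Omega|u|^2|\nabla\varphi|\lesssim\Big(\frac{A_j}{\gamma_jd_j}+A_jR_j\Big)\|\nabla u\|_2^2,
\]
and $R_j\le1/\gamma_j$.

\smallskip
Argument for \eqref{T3}: Extend $T$ by $T_b$ into the hairs, and read both functions in the coordinates $\xi$. Then
\[
 \int_\Omega T\varphi_3\,dx=\int T\,\tilde v\cdot\nabla_\xi X_3\,d\xi .
\]
Replacing $\tilde v$ by $(v,0,0)$ changes this by at most a constant times $A_j\,4^jd_j\,y_{j+1}R_j^2=4^jR_j^2$. Let $z(s)=X_3(s,0,0)$ be the height along $\CC$. On $W_j$ we have $\partial_sX_3=z'(s)+O(y_j)$ and $T_b=T_b(X(s,0,0))+O(y_j)$. Hence
\[
 \int_\Omega T\varphi_3=\Theta+\int(T-T_b)\,v\,z'(s)\,d\xi+O\big(y_j+4^jR_j^2\big).
\]
The error is at most $\Theta/2$ for large $j$.

By (A), $z'$ vanishes unless $X(s,0,0)$ lies in a fixed compact subset of $U$. Choose $\zeta\in C_c^\infty(U)$ equal to $1$ near this subset. For large $j$ we may replace $T-T_b$ in the last integral by $f=\zeta(T-T_b)\in H^1_0(\Omega)$. Since $\|v\|_2\lesssim A_j^{1/2}$ and $\|\nabla f\|_2\lesssim1+\|\nabla T\|_2$, the estimate \eqref{P1} gives \eqref{T3}.
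\end{proof}

\subsection{Proof of Theorem \ref{main}}

We take $h$ from \eqref{hdef}. The middle inequality between the dissipation and $\underline\Nu$ in \eqref{mainbound} is \eqref{DNu}.

\medskip
\textbf{Upper bound.} By \eqref{DNu} and \eqref{tempbound}, $D\lesssim\Ra\,(1+D^{\frac13})+o(1)$. For $\Ra\ge1$ this gives $\limsup_{t\to\infty}D\lesssim\Ra^{\frac32}$. Using \eqref{tempbound} once more,
\begin{equation}\label{upper}
 \limsup_{t\to\infty}\,(N+\Nu_t)\lesssim\Ra^{\frac12}.
\end{equation}

\medskip
\textbf{Lower bound.} Let $j\ge j_1$. We insert the field of Lemma \ref{testfield} into \eqref{weaku}, divide by $\Ra$ and average in time. The term with the time derivative is $o(1)$ by \eqref{growth}. From \eqref{T1}, \eqref{T2}, \eqref{T3} and \eqref{tempbound} we obtain
\begin{equation}\label{key}
 1\lesssim\Big(\frac{A_j}{\gamma_j}\big(1+D^{\frac13}\big)\Big)^{\frac12}
 +\frac{(A_j\gamma_jD)^{\frac12}}{\Ra}
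 +\frac{A_jD}{\Pra\,\Ra\,\gamma_jd_j}+o(1).
\end{equation}
The three terms express the three ways in which the buoyancy around the band can be offset: by a change of temperature, by drag, or by Reynolds stress. Each of them requires dissipation.

We choose $j$ as the largest index with $\gamma_jd_j^{1/2}y_j\le(\Ra/P)^{1/2}$. Then
\begin{equation}\label{choice}
 \gamma_j\simeq\Big(\frac\Ra P\Big)^{\frac12}d_j^{-\frac12}y_j^{-1},\qquad j\simeq\log\frac\Ra P .
\end{equation}
Since $P\le1$, we have $j\to\infty$ as $\Ra\to\infty$, uniformly in $\Pra$. Also $A_j/\gamma_j\to0$ as $j\to\infty$. We can therefore fix $\Ra_0$ so that, for $\Ra\ge\Ra_0$, we have $j\ge j_1$ and the term $(A_j/\gamma_j)^{1/2}$ can be absorbed in the left-hand side of \eqref{key}.

Define $\omega=\omega(t)\ge0$ by
\[
 D=\omega\,P^{\frac12}\Ra^{\frac32}d_j^{\frac32}y_j^2 .
\]
Using \eqref{choice} and $A_j\simeq(d_jy_j)^{-1}$, we compute
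\[
 \frac{A_jD^{\frac13}}{\gamma_j}\simeq\omega^{\frac13}P^{\frac23}y_j^{\frac23},\qquad
 \frac{A_j\gamma_jD}{\Ra^2}\simeq\omega,\qquad
 \frac{A_jD}{\Pra\,\Ra\,\gamma_jd_j}\simeq\omega\,\frac P\Pra\,y_j^2 .
\]
Thus \eqref{key} becomes
\[
 1\lesssim\omega^{\frac16}+\omega^{\frac12}+\omega+o(1),
\]
and so $\liminf_{t\to\infty}\omega\gtrsim1$. Finally, $\mu=\varepsilon/4$ and \eqref{choice} give
\[
 d_j^{\frac32}y_j^2\simeq j^{-\frac32-\frac72\mu}\gtrsim\big(\log(\Ra/P)\big)^{-\frac32-\varepsilon}.
\]
This proves the first inequality in \eqref{mainbound}.\qed

\subsection{Proof of Theorem \ref{wall}}

The upper bound is contained in \eqref{upper}. In view of \eqref{mainbound}, it remains to show that
\begin{equation}\label{NuN}
 \Nu_t\lesssim1+N\qquad\text{for }t\ge1 .
\end{equation}
Let $g$ be Lipschitz on $[0,1]$ with $g(0)=g(1)=0$ and $|g|\le1$, and let $G(T)=\int_0^Tg$. By the assumption on $T_b$ we have $|g(T)|\le\operatorname{Lip}(g)\,|T-T_b|$ on $U\cap\Omega$, so $g(T)\in H^1_U$. Testing \eqref{weakT} with $g(T)$ and with $x_3g(T)$ gives
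\begin{align}
 \frac d{dt}\int_\Omega G(T)&=-\int_\Omega g'(T)|\nabla T|^2,\label{ren1}\\
 \frac d{dt}\int_\Omega x_3G(T)&=\int_\Omega u_3G(T)-\int_\Omega g(T)\partial_3T-\int_\Omega x_3g'(T)|\nabla T|^2 .\label{ren2}
\end{align}
Let $k\ge2$. We apply \eqref{ren1} with $g(T)=\min\{kT,1\}-T$ and with its reflection under $T\mapsto1-T$. This gives, uniformly in $k$,
\[
 k\,\big\la\big(\mathbf 1_{\{T<1/k\}}+\mathbf 1_{\{T>1-1/k\}}\big)|\nabla T|^2\big\ra_t=2N+O(1/t).
\]
For $g_k(T)=\min\{kT,1,k(1-T)\}$ the left-hand side equals $\la|g_k'(T)||\nabla T|^2\ra_t$. Hence \eqref{ren2} yields $|\la u_3G_k(T)\ra_t|\lesssim1+N$, uniformly in $k$. Since $G_k(T)\to T$ uniformly as $k\to\infty$, \eqref{NuN} follows.\qed

\section{Notation}

\begin{itemize}
\item $x_3$ is the height, and $\xi=(s,y,\rho)$ are the coordinates along $\CC$, across $\CC$ and normal to the wall.
\item The band $W_j$ has width $d_j$ and height comparable to $y_j$. Its hairs have spacing $\lambda_j$ and radius $r_j$, and they are cut off within the radius $R_j$.
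\item $\gamma_j$ is the gain in the Poincar\'e inequality on $W_j$, and $1/A_j$ is the cross-section of $W_j$ up to constants.
\item $D$, $N$ and $\Nu_t$ are the averages over $[0,t]$ of the integrals of $|\nabla u|^2$, $|\nabla T|^2$ and $u_3T$ over $\Omega$.
\item $\|\cdot\|_2$ is the norm of $L^2(\Omega)$, $(\cdot)_+$ is the positive part, and $P=\min\{\Pra,1\}$.
\end{itemize}

\section{Appendix}

\subsection{Existence of weak solutions}

Leray's construction needs no regularity of $\partial\Omega$. Let $u_0\in H$ and $0\le T_0\le1$. Choose smooth, compactly supported, divergence-free fields that are orthonormal in $L^2$ and have dense span in $V$, and let $V_n$ be the span of the first $n$.

For $v\in C([0,n];V_n)$, the linear equation \eqref{weakT} with velocity $v$ has a unique solution, which depends continuously on $v$. Testing with $(T-1)_+$ and $(-T)_+$, which lie in $H^1_U$, shows that $0\le T\le1$. Inserting $T$ into the Galerkin approximation of \eqref{weaku} defines a compact map of $C([0,n];V_n)$ into a fixed ball. Schauder's theorem gives a fixed point $(u^n,T^n)$.

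The energy identity, and the test function $T^n-T_b$, bound $\nabla u^n$ and $\nabla T^n$ in $L^2$ on bounded time intervals. The embedding $H^1_0(\Omega)\subset L^2(\Omega)$ is compact for every bounded open set. Hence, along a subsequence, $u^n$ converges strongly and $T^n$ weakly in $L^2$ on bounded time intervals. This suffices to pass to the limit in \eqref{weaku}, \eqref{weakT} and \eqref{energy}.

\subsection{Verification of Assumption (A)}\label{app-examples}

Suppose that a plane $\{x_3=c\}$ cuts a smooth part of $\partial\Omega_0$ transversally along a closed curve. Suppose also that this curve contains points $Q_1,Q_2\in U$ with $T_b(Q_1)\ne T_b(Q_2)$. Use coordinates $(\sigma,x_3)$ on the wall, with $\sigma$ running along the curve. Let $g(\sigma)$ be smooth, rising from $0$ to $1$ near $Q_1$, falling back to $0$ near $Q_2$, and constant elsewhere.

For small $\theta>0$, the curve $x_3=c+\theta g(\sigma)$ is horizontal outside a compact subset of $U$. Along it, $\theta^{-1}\oint T_b\,dx_3$ is as close to $T_b(Q_1)-T_b(Q_2)$ as we wish. This gives (A) for the first and third examples of the introduction.

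In the second example $U=\R^3$. Let $R$ be the radius of the cylinder and $\alpha\in(0,\pi)$ its tilt. In cylindrical coordinates $(\vartheta,z)$ on the side wall,
\[
 T_b=1-z,\qquad x_3=z\cos\alpha+R\sin\alpha\cos\vartheta .
\]
So $dT_b\wedge dx_3\ne0$ wherever $\sin\vartheta\ne0$. By Stokes' theorem, any small circle around such a point satisfies (A).

\subsection{Walls with finitely many scales}

Infinitely many bands are needed only to let $\Ra\to\infty$. Fix $L\ge j_1$ and replace all hairs with $j>L$ by the solid wedge $\{0\le\rho\le y\le y_{L+1}\}$. The resulting domain is Lipschitz, and Lemma \ref{poincare} still holds.

In the proof of Proposition \ref{cutoff}, replace $K$ by $K'=\min\{K,L+1\}$, and set $\chi=1$ if $J\ge K'$. If $K'<K$, then $f$ vanishes on $F$, so Step 1 is unchanged. The sums in Steps 2 and 3 only lose terms.

The upper bound in \eqref{mainbound} therefore holds for all $\Ra\ge\Ra_0$, with a constant independent of $L$. The lower bound holds, also with a constant independent of $L$, as long as the index in \eqref{choice} is at most $L$. This covers the range $\Ra/P\le\gamma_L^2d_Ly_L^2\simeq16^LL^{-3-3\mu}$. Each further scale of roughness thus extends the guaranteed ultimate range by a factor of about $16$, in qualitative agreement with the simulations of \cite{ZSSVL19}.

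\end{document}
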